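# The planar Vlasov–Poisson–Boltzmann system with large data: global regularity and relaxation at every collision frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the hard-sphere Vlasov–Poisson–Boltzmann system on the torus, for data depending on one space variable and three velocity variables. For every collision frequency $\nu>0$ and every smooth, rapidly decaying datum, of any size, the solution is globally smooth and converges to the Maxwellian like $e^{-c\nu t}$. Its $L^p$ norms, $p<\infty$, are bounded uniformly in time and as $\nu\to0$. The total time during which the electric field exceeds a given level is $O(1/\nu)$. Thus, in planar geometry, global existence and relaxation require no smallness threshold.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. We study $F(t,x,v)\ge0$, with $x\in\mathbb T$ and $v=(v_1,v_\perp)\in\mathbb R^3$, solving
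$$DF:=(\partial_t+v_1\partial_x+E\partial_{v_1})F=\nu Q(F,F),\qquad E=E[F].\tag{1.1}$$
Here $E[h]$ is the mean-zero solution of $\partial_xE[h]=\lambda(\int h\,dv-\iint h\,dx\,dv)$, with $\lambda\ge0$. The hard-sphere operator is $Q(f,g)=Q^+(f,g)-fL[g]$, where
$$Q^+(f,g)(v)=\iint|v-v_*|f(v')g(v_*')\,d\sigma\,dv_*,\qquad L[g](v)=\int|v-u|g(u)\,du,$$
and $v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$. Measures on $\mathbb S^2$ are normalized to total mass one. Solutions of (1.1) are the planar solutions of the Vlasov–Poisson–Boltzmann (VPB) system on $\mathbb T^3\times\mathbb R^3$. For $\lambda=0$, (1.1) is the Boltzmann equation.

A basic question for weakly collisional plasmas is which data give global classical solutions that relax to equilibrium when $\nu$ is small.

### Previous results

*Near equilibrium.* Guo [11] proved stability of the Maxwellian for hard-sphere VPB at fixed $\nu$. Chaturvedi, Luk and Nguyen [6] treated Sobolev perturbations of size $\nu^{1/3}$ for Landau collisions. Lei, Liu, Xiao and Zhao [13] treated size $\nu^{1/(1+2s)}$ for non-cutoff Boltzmann collisions of order $2s$; their formal cutoff endpoint $s=0$ is size $\nu$. For Landau collisions, small Gevrey data may be taken independent of $\nu$ [1], while planar plasma echoes inflate Sobolev norms just above size $\nu^{1/3}$ [19]. For linear Fokker–Planck collisions, Luo [15] constructed echo solutions that eventually relax.

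*Large data.* For VPB, Lions [14] constructed renormalized solutions. For the planar equation without field, Cercignani [5], Biryuk, Craig and Panferov [2], and Wynter [18] treated kernels truncated at small relative speed. Very recently Zhu [20] treated true hard spheres without field, propagating weighted pointwise bounds on every finite time interval.

*Relaxation from large data.* The convergence rates of Desvillettes and Villani [7] and of Gualdani, Mischler and Mouhot [10] are conditional on bounds uniform in time. See [12] for a recent criterion.

### Results

Write $\|h\|_{n,k}=\max_{|\alpha|\le n}\sup_{x,v}\langle v\rangle^k|\partial_{x,v}^\alpha h|$ and $\|h\|_k=\|h\|_{0,k}$. Let $\mathcal S$ be the space where all these norms are finite.

Fix $\lambda\ge0$, any $\nu_0>0$, and any $0\le F_0\in\mathcal S$ with $\iint F_0=1$. Vacuum is allowed, and other masses and periods reduce to this case by scaling. Let $\mu(v)$ be the Maxwellian of mass one with
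$$\int v\mu=\iint vF_0,\qquad \int|v|^2\mu=\iint|v|^2F_0+\lambda^{-1}\int E[F_0]^2.$$
Terms containing $\lambda^{-1}$ are omitted when $\lambda=0$.

**Theorem 1.** *Let $0<\nu\le\nu_0$.*

*(a) Equation (1.1) has a unique nonnegative solution $F\in C^1([0,\infty);\mathcal S)$ with $F(0)=F_0$.*

*(b) For every $k$ and all $t\ge0$,*
$$\|F(t)-\mu\|_k+\|E(t)\|_{C^1}\le C(F_0,\lambda,\nu,k)\,e^{-c\nu t}.$$
*The constant $c>0$ depends only on $\lambda$, $\nu_0$ and the temperature of $\mu$.*

**Theorem 2.** *The following hold with constants independent of $\nu\in(0,\nu_0]$.*

*(a) $\sup_{t\ge0}\|F(t)\|_{L^p}\le C_p$ for $1\le p<\infty$.*

*(b) Let $\mathcal M$ be the set of $x$-independent Maxwellians of mass one. For every $\varepsilon>0$,*
$$\big|\{t\ge0:\ \|E(t)\|_{L^\infty}+\operatorname{dist}_{L^1}(F(t),\mathcal M)>\varepsilon\}\big|\le C_\varepsilon/\nu.$$

To our knowledge, Theorem 1(a) with $\lambda>0$ is the first global regularity theorem for VPB with inhomogeneous data of unrestricted size. Theorems 1(b) and 2 appear to be new even for $\lambda=0$, where they make large-data relaxation unconditional in planar geometry. In view of [20], we do not claim Theorem 1(a) with $\lambda=0$ as new. Our proof does not use [20].

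The time scale $1/\nu$ is optimal, since homogeneous solutions are functions of $\nu t$. We do not treat non-planar data or the non-cutoff kernels of [13]. We also do not prove that the prefactor in Theorem 1(b) is uniform in $\nu$, or that $\mathcal M$ can be replaced by $\{\mu\}$ in Theorem 2(b).

### Method

In one dimension, interaction functionals of Glimm–Bony type [3] count *crossings* of particles, which occur at rate $|v_1-v_{*1}|$. Collisions occur at the larger rate $|v-v_*|$. The main estimate, Lemma 5.1, shows that in $L^p$ the gain from collisions with $|v_1-v_{*1}|\ll|v-v_*|$ is absorbed by the loss term. It also shows that only crossings with a population of small mass matter. We count crossings in the presence of the field by using an angle in the relative phase plane. Bounds uniform in time then come from a lower bound for the collision frequency along every trajectory.

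Several ideas are borrowed. The use of entropy to make local mass small goes back to Crandall and Tartar [16], and Cercignani [5] brought Bony's functional to the Boltzmann equation. Section 7 follows the compactness method of [14]. Section 8 combines a splitting in the spirit of [10] with a moment functional as in [9, 11].

### Conventions and quoted facts

Constants $C,c>0$ may depend on $F_0,\lambda,\nu_0$ and on indices such as $k,p$, but not on $\nu$ or time. Constants written $C_\nu$ may also depend on $\nu$. We put $\rho=\int F\,dv$. A *characteristic* solves $\dot X=V_1$, $\dot V=(E(t,X),0,0)$; this flow preserves Lebesgue measure. Fix a smooth even $\chi:\mathbb R\to[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$.

We use four standard facts.

**(F1)** If $f\ge0$, $\int f\langle v\rangle^2<\infty$ and $f'f_*'=ff_*$ a.e., then $f$ is zero or a Maxwellian [17].

**(F2)** If $f_n,g_n$ are bounded in $L^2_{t,x,v}$ and $(\partial_t+v_1\partial_x)f_n=\partial_{v_1}g_n$, then $\int f_n\varphi\,dv$ is precompact in $L^2_{\rm loc}$ for each $\varphi\in C_c^\infty(\mathbb R^3)$ [8].

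**(F3)** If $f$ is supported in $\{|v|\le r\}$, then $\|Q^+(f,f)\|_{H^1}\le C_r\|f\|_{L^2}^2$ [4, 14].

**(F4)** The maps $h\mapsto Q^+(h,\mu)$ and $h\mapsto\mu L[h]$ are bounded on $L^2(\mu^{-1}dv)$. The operator $\mathbf Lh=2Q^+(h,\mu)-L[\mu]h-\mu L[h]$ is symmetric there, with kernel $\operatorname{span}\{1,v,|v|^2\}\mu$. If $P$ is the orthogonal projection on this kernel and $h^\perp=h-Ph$, then $\langle\mathbf Lh,h\rangle\le-c\|\langle v\rangle^{1/2}h^\perp\|^2$ [11, 17].

## 2. The collision operator

Describe a collision by its incoming velocities $u,w$ and one outgoing velocity $v=\frac{u+w}2+\frac{|w-u|}2\sigma$. With $dm=|w-u|\,d\sigma\,du\,dw$,
$$\int\varphi\,Q^+(f,g)\,dv=\int\varphi(v)f(w)g(u)\,dm.$$
Put
$$a=\frac{|v-u|}{|w-u|},\qquad b=\frac{|v-w|}{|w-u|},\qquad\omega=\frac{w-u}{|w-u|}.$$
The point $v$ is uniformly distributed on the sphere with diameter $[u,w]$. Hence $a^2+b^2=1$ and $dm=\pi^{-1}\delta_0((v-u)\cdot(v-w))\,du\,dv\,dw$. Exchanging $u$ and $w$ preserves $dm$ and exchanges $a$ and $b$. In particular $Q^+$ is symmetric.

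Integrating out the delta function gives Carleman's formula
$$dm=\frac{dA(w)}{\pi|v-u|}\,du\,dv=4a^{-3}|v-u|\,d\omega\,du\,dv.\tag{2.1}$$
Here $dA$ is area on the plane through $v$ orthogonal to $v-u$, and $\omega$ ranges over the hemisphere $a=\omega\cdot\frac{v-u}{|v-u|}>0$. The variable $a\in(0,1)$ has density $2a$ under $d\sigma$ and density $\frac12$ under $d\omega$. So, for $j\ge0$ and $j>2$ respectively,
$$\int\varphi(w)g(u)a^j\,dm=\frac2{j+2}\int\varphi L[g],\qquad\int\varphi(v)g(u)a^j\,dm=\frac2{j-2}\int\varphi L[g].\tag{2.2}$$

For $R\ge1$ let $[v]=(R^2+|v|^2)^{1/2}$. Ptolemy's inequality in $\mathbb R^4$, applied to $(0,R),(u,0),(v,0),(w,0)$, gives $[v]\le a[w]+b[u]$. Let $\mathcal A=\{a[w]\ge b[u]\}$. For $k\ge2$,
$$[v]^k\le2^ka^k[w]^k\ \text{ on }\mathcal A,\qquad [v]^k\le4a^k[w]^k\ \text{ if }[v]\ge k[u].\tag{2.3}$$
Let $Q_{\mathcal A}$ be $Q^+$ with $dm$ restricted to $\mathcal A$. By symmetry,
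$$|Q^+(f,g)|\le Q_{\mathcal A}(|f|,|g|)+Q_{\mathcal A}(|g|,|f|).\tag{2.4}$$

Outside Section 5 we take $R=1$. For $k\ge34$ and $f,g\ge0$, (2.1) and (2.3) give
$$\langle v\rangle^kQ_{\mathcal A}(f,g)\le\|f\|_k\Big(\tfrac14L[g]+C\int g\langle u\rangle\,du\Big).\tag{2.5}$$
Indeed, the region $\langle v\rangle\ge k\langle u\rangle$ contributes at most $\frac8{k-2}\|f\|_kL[g]$, and elsewhere $|v-u|\le(k+1)\langle u\rangle$. In particular,
$$\|Q_{\mathcal A}(f,g)\|_k+\|fL[g]\|_k\le C\|f\|_{k+1}\|g\|_5.\tag{2.6}$$

Finally let $|f|_k=\|\langle v\rangle^{k+2}f\|_{L^4_v}$. For $k\ge2$,
$$\langle v\rangle^k|Q^+(f,g)|\le C|f|_k|g|_k,\qquad|L[f]|\le C\langle v\rangle|f|_k.\tag{2.7}$$
The second bound is Hölder's inequality. For the first, use $\langle v\rangle\le\langle u\rangle\langle w\rangle$ and apply Cauchy–Schwarz at fixed $v$ with the weights $(\langle u\rangle/\langle w\rangle)^{\pm3}$. The integrals of $\langle w\rangle^{-3}$ over planes are uniformly bounded. By (2.1), the square of the factor containing $g$ is therefore at most
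$$C\int\frac{\langle u\rangle^{2k+3}g^2}{|v-u|}\,du\le C|g|_k^2\Big(\int\frac{du}{\langle u\rangle^2|v-u|^2}\Big)^{1/2}\le C|g|_k^2.$$
The other factor is symmetric.

## 3. Local theory and conservation laws

**Proposition 3.1.** *There is a unique maximal nonnegative solution $F\in C^1([0,T^*);\mathcal S)$. If $T^*<\infty$, then $\sup_{t<T^*}\|F(t)\|_5=\infty$.*

*Proof.* Suppose $Dh+\nu Lh=S$, where $L\ge0$ and $\langle v\rangle^k|S|\le\frac12\nu Ly+\gamma(t)$ for a constant $y\ge0$. Integration along characteristics gives
$$\|h(t)\|_k\le\|h(0)\|_k+\tfrac12y+\int_0^t\big(\gamma+k\|E\|_{L^\infty}\|h\|_k\big).\tag{3.1}$$

Put $F^0=F_0$. Let $D^j$ be the operator $D$ with field $E[F^j]$, and solve
$$D^jF^{j+1}+\nu L[F^j]F^{j+1}=\nu Q^+(F^j,F^j),\qquad F^{j+1}(0)=F_0.$$
The iterates are nonnegative and take values in $\mathcal S$.

Apply $\partial^\alpha$, using the Leibniz rule for $Q^+$, and then (2.4). Estimate $2Q_{\mathcal A}(|\partial^\alpha F^j|,F^j)$ by (2.5) and the other collision terms by (2.6). For $y_{n,k}(t)=\max_{j\le J}\sup_{s\le t}\|F^j(s)\|_{n,k}$ and $k\ge34$, (3.1) yields
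$$y_{0,k}\le2\|F_0\|_k+C\int_0^t(1+y_{0,5})\,y_{0,k},$$
$$y_{n,k}\le2\|F_0\|_{n,k}+C\int_0^t(1+y_{n-1,k+1})^2(1+y_{n,k})\qquad(n\ge1).$$
So all these norms are bounded, uniformly in $J$, on an interval determined by $\|F_0\|_{34}$.

The differences $d^j=F^j-F^{j-1}$ satisfy
$$(D^j+\nu L[F^j])d^{j+1}=\nu\big(2Q^+(d^j,F^j)-Q^+(d^j,d^j)-F^jL[d^j]\big)-E[d^j]\partial_{v_1}F^j.$$
For small $T$, the same estimates give $\sup_{[0,T]}\|d^{j+1}\|_{34}\le(\frac12+CT)\sup_{[0,T]}\|d^j\|_{34}$. By interpolation the iterates converge in $\mathcal S$.

Applied to two solutions, the difference estimate gives uniqueness. Applied to one solution, the inequalities for $y_{n,k}$ show that a bound on $\|F\|_5$ controls every norm on finite intervals. This gives the continuation criterion. ∎

Mass, momentum and $\iint|v|^2F+\lambda^{-1}\int E^2$ are conserved. With integrals over $x,v,v_*,\sigma$, define
$$\mathcal N=\int|v-v_*|FF_*,\qquad\mathcal Q=\int|v-v_*|\,|F'F'_*-FF_*|,$$
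$$\mathcal D=\int|v-v_*|\big(\sqrt{F'F'_*}-\sqrt{FF_*}\big)^2.$$
Then $\|Q^+(F,F)\|_{L^1}=\mathcal N$ and $\|Q(F,F)\|_{L^1}\le\mathcal Q\le2\sqrt{\mathcal N\mathcal D}$.

The H-theorem gives $\iint F\log F(t)+\nu\int_0^t\mathcal D\le\iint F_0\log F_0$. To justify it in the presence of vacuum, compute with $F+\varepsilon e^{-|v|^2}$; the error is $O(\varepsilon|\log\varepsilon|)$ on compact time intervals. Thus
$$|E|\le\lambda,\quad\partial_xE\ge-\lambda,\quad\iint F(\langle v\rangle^2+|\log F|)\le C,\quad\nu\int_0^{T^*}\mathcal D\le C.\tag{3.2}$$
For $\Lambda\ge2$ and measurable $S\subset\mathbb T$, it follows that
$$\iint F\,\mathbf 1_{\{F>\Lambda\text{ or }|v|>\Lambda\}}\le\frac C{\log\Lambda},\qquad\int_S\rho\le C\Lambda^4|S|+\frac C{\log\Lambda}.\tag{3.3}$$

## 4. Counting collisions

For two points $(x,v)$ and $(y,u)$, write $\xi=x-y\in[-\frac12,\frac12)$ and $U=v_1-u_1$. Let $0<\ell\le\frac18$. Let $\zeta(v,u)\in[0,1]$ be smooth, with gradient bounded by an absolute constant. Define
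$$\vartheta=\frac12-\frac1\pi\arctan\frac U\xi,\qquad\Theta=\vartheta\,\chi(\xi/\ell)\,\zeta\in[0,1],$$
$$I[h,G]=\int h(x,v)G(y,u)\,\Theta\,dx\,dv\,dy\,du.$$

**Lemma 4.1.** *If $h,G\ge0$ are Lipschitz and decay rapidly in velocity, together with their first derivatives, then*
$$\frac d{dt}I[h,G]+\int h(x,v)G(x,u)|U|\zeta\,dx\,dv\,du\le I[Dh,G]+I[h,DG]+C\int h(x,v)G(y,u)\Big(1+\frac{|U|\zeta}\ell\Big).$$

*Proof.* After integrating by parts, we must differentiate $\Theta$ along the two-particle flow. Put $e=E(x)-E(y)$. Away from $\xi=0$, the gradient of $\vartheta$ is $O((\xi^2+U^2)^{-1/2})$, which is locally integrable. Across $\xi=0$, $\vartheta$ jumps by $-\operatorname{sgn}U$. Therefore, in distributions,
$$(U\partial_\xi+e\partial_U)\vartheta=-|U|\delta_0(\xi)+\frac1\pi\,\frac{U^2-\xi e}{\xi^2+U^2}.$$
Since $\partial_xE\ge-\lambda$, we have $\xi e\ge-\lambda\xi^2$. So the last term is at most $\max(1,\lambda)/\pi$. The derivatives of $\chi(\xi/\ell)$ and $\zeta$ contribute at most $C|U|\zeta/\ell$ and $C\lambda$. ∎

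**Lemma 4.2.** *For $0\le s\le t<T^*$ and $0<\varepsilon<1$,*
$$\int_s^t\mathcal Q\le\varepsilon(1+t-s)+\frac C\varepsilon\int_s^t\mathcal D.\tag{4.1}$$

*Proof.* Let $\mathcal X=\int|v_1-v_{*1}|FF_*$. Multiply the inequality
$$FF_*\le2F'F_*'+2\big(\sqrt{F'F_*'}-\sqrt{FF_*}\big)^2$$
by $|v-v_*||\sigma_1|=|v_1'-v_{*1}'|$ and integrate. Since $\int|\sigma_1|\,d\sigma=\frac12$, the pre-post collisional change of variables gives $\mathcal N\le4\mathcal X+4\mathcal D$.

By (3.3), we may fix $\ell$ so that every interval of length $4\ell$ carries mass at most $1/(16\nu_0)$ at all times. Apply Lemma 4.1 with $h=G=F$ and $\zeta=1$, using $DF\le\nu Q^+(F,F)$. This gives $\dot I+\mathcal X\le\mathcal N/8+C$, and hence $\mathcal N\le-8\dot I+8\mathcal D+C$. Since $0\le I\le1$,
$$\int_s^t\mathcal N\le C(1+t-s)+8\int_s^t\mathcal D.$$
Now use $\mathcal Q\le2\sqrt{\mathcal N\mathcal D}$. ∎

We also need the flux across a single characteristic $(X,V)$. In this context write $U=u_1-V_1(t)$, and let $\{\cdot\}$ denote the fractional part. Since $D\{y-X\}=U(1-\delta_0(y-X))$, every smooth, rapidly decaying $h(t,y,u)$ satisfies
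$$\int Uh(t,X(t),u)\,du=\iint Uh+\iint\{y-X\}Dh-\frac d{dt}\iint\{y-X\}h.\tag{4.2}$$

**Lemma 4.3.** *There is $c_*>0$, independent of $\nu$, such that along every characteristic*
$$\nu\int_s^tL[F](\tau,X(\tau),V(\tau))\,d\tau\ge c_*\nu(t-s)-C\qquad(0\le s\le t<T^*).\tag{4.3}$$

*Proof. Step 1.* We claim that there is $c_1>0$ such that, whenever $\mathcal D(t)\le c_1$, each of the sets $\{\pm v_1\ge2\lambda+3\}$ carries mass at least $c_1$.

Otherwise there are states $F_n(x,v)$ of mass one, with the energy and entropy bounds of (3.2), for which $\mathcal D$ and one of these masses tend to zero. The set $\{\rho_n\ge\frac12\}$ carries mass at least $\frac12$, so by (3.3) it has measure at least $c$. By Chebyshev's inequality, it contains a point $x_n$ at which $f_n=F_n(x_n,\cdot)$ has bounded mass, energy and entropy, while its dissipation and its mass in the half-space tend to zero.

A subsequence converges weakly in $L^1$ to some $f$ with $\int f\ge\frac12$. Then $f_n\otimes f_n\rightharpoonup f\otimes f$, and so $f'f'_*=ff_*$. By (F1), $f$ is a Maxwellian. But $f$ vanishes on a half-space, a contradiction.

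*Step 2.* Let $J$ be an interval of length $2$ with $\int_J\mathcal D\le c_2$, where $c_2\le c_1$. Choose $t_1$ in its first half with $\mathcal D(t_1)\le c_1$. By reflection we may assume $V_1(t_1)\le0$.

Solve $D\varphi=0$, where $\varphi(t_1)\in[0,1]$ is a smooth function of $u_1$ that vanishes for $u_1\le2\lambda+2$ and equals $1$ for $u_1\ge2\lambda+3$. Put $h=F\varphi$. During $[t_1,t_1+1]$ we have $U\ge2$ on the support of $h$.

Let $m=\iint h(t_1)\ge c_1$ and $e=\nu\int_J\mathcal Q$. By (4.1), $e\le C\sqrt{c_2}$. The mass of $h$ stays within $e$ of $m$. Integrating (4.2) over $[t_1,t_1+1]$ gives
$$\int_JL[F](\tau,X,V)\,d\tau\ge2(m-e)-e-(m+e)\ge c_1/2,$$
provided $c_2$ is small.

*Step 3.* By (3.2), any family of disjoint intervals contains at most $C/\nu$ members with $\int_J\mathcal D>c_2$. Dividing $[s,t]$ into intervals of length $2$ proves (4.3). ∎

## 5. Bounds in $L^p$

In this section $p\ge2$, and either $k=0$ or $k\ge130$. We put $g=[v]^kF$. The following lemma concerns functions of velocity alone.

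**Lemma 5.1.** *There are $K,N\ge1$, depending only on $p$ and $k$, with the following property. Let $R\ge1$, $\Lambda\ge2$ and $\eta>0$. Suppose $F$ is bounded and rapidly decaying, $G\ge0$, and $0\le F-G\le\Lambda\mathbf 1_{|v|\le2\Lambda}$. Set*
$$\mathcal L=\int g^pL[F]\,dv,\qquad\mathcal C=\iint g(w)^pG(u)\,|w_1-u_1|\,\mathbf 1_{|w-u|\le N[u]}\,du\,dw.$$
*Then*
$$\int g^{p-1}[v]^kQ^+(F,F)\,dv\le\tfrac14\mathcal L+K\mathcal C+\eta\int g^p+C(p,k,R,\Lambda,\eta)\int F\langle v\rangle.\tag{5.1}$$

*Proof.* For a set $S$ of collisions, $0\le H\le F$ and $j\ge0$, Hölder's inequality gives
$$\int_Sg(v)^{p-1}g(w)H(u)a^j\,dm\le\Big(\int_Sg(v)^pF(u)a^j\,dm\Big)^{1-\frac1p}\Big(\int_Sg(w)^pH(u)a^j\,dm\Big)^{\frac1p}.\tag{5.2}$$

Let $\delta<\frac18$. Call a collision *thin* if $\min(a,b,|\omega_1|)\le\delta$. For fixed $u$ and $v$, the thin collisions have $d\omega$-measure at most $2\delta$. By (2.1) and (2.2), if $S$ consists of thin collisions and $j\ge3$, then (5.2) is at most $(8\delta)^{1/2}\mathcal L$.

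Put $N=(k+2)/\delta$. Let $S_0$ be the set of collisions that are not thin and satisfy $|w-u|\le N[u]$. We first reduce to $S_0$.

*The case $k\ge130$.* By (2.4), the left side of (5.1) is at most
$$2\int_{\mathcal A}g(v)^{p-1}g(w)F(u)\frac{[v]^k}{[w]^k}\,dm.$$
By (2.3), (5.2) and (2.2), the region $[v]\ge k[u]$ contributes at most $\frac{16}{k-2}\mathcal L\le\frac18\mathcal L$. Thin collisions contribute at most $2^{k+1}(8\delta)^{1/2}\mathcal L$. The remaining collisions have $|w-u|=|v-u|/a\le N[u]$, so they lie in $S_0$.

*The case $k=0$.* The integrand $F(v)^{p-1}F(w)F(u)$ and the thin set are symmetric in $u,w$. On the thin set we may restrict to $a\ge b$ at the cost of a factor $2$. There $1\le2^{3/2}a^3$, so the contribution is at most $2^{5/2}(8\delta)^{1/2}\mathcal L$. Off the thin set we restrict instead to $|w|\le|u|$, again at the cost of a factor $2$. These collisions lie in $S_0$.

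In both cases, for $\delta=\delta(k)$ small, the left side of (5.1) is at most
$$\tfrac16\mathcal L+2^{k+1}\int_{S_0}g(v)^{p-1}g(w)F(u)\,dm.$$
Split $F(u)=G(u)+(F-G)(u)$.

On $S_0$ we have $a>\delta$ and $|w-u|\le\delta^{-1}|w_1-u_1|$. By (5.2) with $j=0$, the term containing $G$ is at most
$$2^{k+1}(2\delta^{-3}\mathcal L)^{1-1/p}(\delta^{-1}\mathcal C)^{1/p}\le\tfrac1{24}\mathcal L+K\mathcal C.$$

In the term containing $F-G$, all three velocities lie in a ball $B$ depending on $N,R,\Lambda$. By (2.1) with $u$ and $w$ exchanged, this term is at most
$$C\iint_{B\times B}\frac{g(v)^{p-1}g(w)}{|v-w|}\,dv\,dw,$$
where constants now depend on $R$ and $\Lambda$. The region $|v-w|\le r$ contributes at most $Cr^2\int g^p$, which is at most $\eta\int g^p$ for small $r$. The rest is at most
$$C_r\int_Bg^{p-1}L[F]\le\tfrac1{24}\mathcal L+C_r'\int_BL[F].$$
Since $\int_BL[F]\le C\int F\langle v\rangle$, this proves (5.1). ∎

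**Proposition 5.2.** *Whether $T^*$ is finite or not, $\sup_{t<T^*}\|\langle v\rangle^kF(t)\|_{L^p}<\infty$. If $T^*=\infty$ and $k=0$, the bound is independent of $\nu$.*

*Proof.* We construct a bounded weight with two parts.

The first part extracts damping from the loss term. If $T^*<\infty$, put $\kappa=0$ and $\psi=0$. If $T^*=\infty$, put
$$\psi(t,x,v)=\kappa\nu\int_t^\infty\exp\Big(-\frac\nu4\int_t^sL[F]\,d\tau\Big)ds,$$
integrating along the characteristic through $(t,x,v)$. By (4.3), we can choose $\kappa>0$, independent of $\nu$, so that $0\le\psi\le1$. In both cases $D\psi\le\frac\nu4L[F]-\kappa\nu$.

The second part counts crossings with
$$G=F-\chi(|v|/\Lambda)\min(F,\Lambda).$$
By (3.3), Cauchy–Schwarz and the chain rule,
$$\iint G\,[u]\le\frac{CR}{\sqrt{\log\Lambda}},\qquad\|DG\|_{L^1}\le\nu\mathcal Q+\frac C\Lambda.\tag{5.3}$$
In Lemma 4.1 take $\ell=\frac18$ and $\zeta=\chi(U/(N[u]))$. Then $|U|\zeta\le2N[u]$, and $\zeta=1$ on the set defining $\mathcal C$. Set
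$$Y=\iint g^p,\qquad Z=\iint g^p(1+\psi)+3pK\nu\,I[g^p,G]=\iint Wg^p,$$
where $W=1+\psi+3pK\nu\iint G\Theta\,dy\,du$. For $\Lambda$ large we have $1\le W\le3$, so $Y\le Z\le3Y$.

The equation gives
$$Dg^p\le\frac{pk\lambda}Rg^p+p\nu\big(g^{p-1}[v]^kQ^+(F,F)-g^pL[F]\big).$$
Now let $\mathcal L$ and $\mathcal C$ include integration in $x$. Lemmas 4.1 and 5.1 give
$$\begin{aligned}\dot Z\le{}&\frac{3pk\lambda}RY+3p\nu\big(\tfrac14\mathcal L+K\mathcal C+\eta Y+C'\big)-p\nu\mathcal L+\frac\nu4\mathcal L-\kappa\nu Y\\&+3pK\nu\Big(-\mathcal C+Y\|DG\|_{L^1}+CNY\iint G[u]\Big),\end{aligned}$$
where $C'$ depends on $R,\Lambda,\eta$. The terms in $\mathcal C$ cancel, and the terms in $\mathcal L$ have a nonpositive sum. By (5.3),
$$\dot Z\le\nu\big(-\tfrac\kappa3+\varepsilon+3pK\nu\mathcal Q\big)Z+3pC'\nu,\qquad\varepsilon=\frac{3pk\lambda}{\nu R}+3p\eta+\frac{CR}{\sqrt{\log\Lambda}}.$$

If $T^*<\infty$, then $\int_0^{T^*}\mathcal Q<\infty$ by (4.1), and Gronwall's inequality bounds $Z$.

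If $T^*=\infty$, choose $R$, and then $\Lambda$ and $\eta$, so that $\varepsilon\le\kappa/12$. By (4.1) and (3.2),
$$3pK\nu^2\int_s^t\mathcal Q\le\frac{\kappa\nu}{12}(t-s)+C.$$
Gronwall's inequality gives $Z(t)\le Ce^{-\kappa\nu t/6}Z(0)+CC'$. When $k=0$ we take $R=1$, and none of these choices depends on $\nu$. ∎

## 6. Pointwise bounds and global existence

The flux identity turns $L^p$ bounds into bounds along every trajectory.

**Lemma 6.1.** *For every characteristic, every interval $J$ of length at most one, and every $f\in C^1(J;\mathcal S)$,*
$$\int_J|f(t,X(t),\cdot)|_k^{16}\,dt\le C\sup_J\iint\langle u\rangle^{16(k+3)}|f|^{15}\big(|f|+|Df|\big).\tag{6.1}$$

*Proof.* Let $h=(\langle u\rangle^{k+3}f)^{16}$ and $\gamma=U^2/(1+U^2)$. Apply (4.2) to $hU/(1+U^2)$. Since $|DU|\le2\lambda$,
$$\int_J\int\gamma\,h(t,X(t),u)\,du\,dt\le C\sup_J\big(\|h\|_{L^1}+\|Dh\|_{L^1}\big).$$
Hölder's inequality gives
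$$|f|_k^4=\int h^{1/4}\langle u\rangle^{-4}\le\Big(\int\gamma h\Big)^{1/4}\Big(\int\gamma^{-1/3}\langle u\rangle^{-16/3}\Big)^{3/4}.$$
The last integral is bounded uniformly in $V_1$, because $\gamma^{-1/3}\le1+|U|^{-2/3}$. ∎

If $Df+\nu L[F]f=S$, then (4.3) and $\langle V(t)\rangle\le(1+\lambda(t-s))\langle V(s)\rangle$ give
$$\langle v\rangle^k|f(t,x,v)|\le C_\nu e^{-c_*\nu t/2}\|f(0)\|_k+C_\nu\int_0^te^{-c_*\nu(t-s)/2}\langle V\rangle^k|S(s,X,V)|\,ds.\tag{6.2}$$

**Proof of Theorems 1(a) and 2(a).** By (2.7), $|DF|\le C(|F|_2^2+\langle v\rangle F|F|_2)$. Proposition 5.2 bounds all polynomially weighted $L^p$ norms of $F$, and hence the norms of $|F|_2$ in every $L^q_x$ with $q<\infty$. By Hölder's inequality, the right side of (6.1) with $f=F$ is bounded on $[0,T^*)$.

Apply (6.2) with $S=\nu Q^+(F,F)$, for which $\langle v\rangle^k|S|\le C|F|_k^2$. Summing over unit intervals gives
$$\sup_{t<T^*}\|F(t)\|_k<\infty\quad\text{for every }k.\tag{6.3}$$
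By Proposition 3.1, $T^*=\infty$. Proposition 5.2 with $k=0$, together with conservation of mass, gives Theorem 2(a). ∎

We record one more consequence. The difference $f=F-\mu$ satisfies
$$Df+\nu L[F]f=\nu Q^+(f,F+\mu)-\nu\mu L[f]-E\partial_{v_1}\mu.\tag{6.4}$$
By (2.7) and (6.3), $\langle v\rangle^k$ times the right side is bounded in absolute value by $C_\nu(|f|_k+\|E\|_{L^\infty})$. Also, by (6.3), the right side of (6.1) is at most $C_\nu\sup_J\|f\|_{L^2}^2$, and $\|E\|_{L^\infty}\le\lambda\|f\|_{L^1}\le C_\nu\|f\|_{L^2}^{1/2}$. Hence (6.2) gives
$$\|f(t)\|_k\le C_\nu e^{-c_*\nu t/2}+C_\nu\sup_{s\le t}e^{-c_*\nu(t-s)/4}\|f(s)\|_{L^2}^{1/8}.\tag{6.5}$$
This holds for any $c_*$ for which (4.3) is valid with $C_\nu$ in place of $C$.

## 7. Approach to Maxwellians, uniformly in $\nu$

**Proposition 7.1.** *Let $F_n(t)=F^{\nu_n}(t_n+t)$, $0\le t\le2$, be time translates of the solutions with collision frequencies $\nu_n\in(0,\nu_0]$. Suppose $\int_0^2\mathcal D_n\to0$. Then, along a subsequence, there is $M\in\mathcal M$ such that*
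$$\sup_{[0,2]}\big(\|F_n-M\|_{L^1}+\|E_n\|_{L^\infty}\big)\to0.$$

*Proof. Step 1: the weak limit.* By (4.1), $\int_0^2\mathcal Q_n\to0$. By Theorem 2(a) and the energy bound, we may assume $F_n\rightharpoonup\bar F$ weakly in $L^1$ and in $L^2$.

Consider the solution of the collisionless equation with field $E_n$ and datum $F_n(0)$. It is bounded in $L^2$ and differs from $F_n$ by $o(1)$ in $L^1$. Applying (F2) to it gives
$$\int F_n\varphi\,dv\to\int\bar F\varphi\,dv\quad\text{in }L^1_{t,x}\tag{7.1}$$
for $\varphi\in C_c^\infty$. For such $\varphi$, convergence also holds in $L^2_{t,x}$, by the $L^4$ bound. By the energy bound, (7.1) extends to continuous $\varphi=O(\langle v\rangle)$.

Thus $E_n\to\bar E=E[\bar F]$ in $L^2_{t,x}$, and $\bar F$ solves the collisionless Vlasov–Poisson system. Testing against tensor products shows that $F_nF_{n*}\rightharpoonup\bar F\bar F_*$ in $L^2_{\rm loc}$. Hence $\bar F'\bar F_*'=\bar F\bar F_*$. By (F1), for a.e. $(t,x)$ either $\bar F(t,x,\cdot)=0$ or
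$$\bar F=\varrho\,(\beta/2\pi)^{3/2}e^{-\beta|v-\mathbf u|^2/2},\qquad\varrho=\int\bar F\,dv.$$

*Step 2: there is no vacuum, and the coefficients of $\log\bar F$ are bounded.* The function $e=\int(\bar F^2+\langle v\rangle^2\bar F)\,dv$ lies in $L^\infty_tL^1_x$, and
$$\varrho^{7/5}\le Ce,\qquad\int|\partial_{v_1}\bar F|\,dv\le C\varrho\beta^{1/2}\le Ce^{2/3}.$$
So $(\partial_t+v_1\partial_x)\bar F\in L^1$. Along a.e. straight line $s\mapsto(s,x+sv_1)$, and for a.e. $v_\perp$, $\bar F$ is therefore represented by an absolutely continuous function $y$ with
$$\dot y=\bar E\beta(v_1-\mathbf u_1)\,y.$$
The coefficient is read as zero in vacuum.

Consider a maximal interval on which one such $y$ is positive. The coefficient does not depend on $v_\perp$. So the function attached to any other admissible $v_\perp$ has a constant ratio to $y$ on this interval. These ratios determine $\beta$, so $\beta$ is constant there. The formula for $\bar F$ then gives
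$$\Big|\frac d{ds}\log y\Big|\le\lambda\beta|v-\mathbf u|\le C(\beta)\,(1+\varrho+|\log y|),\tag{7.2}$$
with $C(\beta)$ locally bounded. Since $\varrho$ is integrable along a.e. line, $y$ cannot reach zero. Thus (7.2) holds on all of $(0,2)$.

For a.e. $t'$, the set $\{x':\varrho(t',x')\ge\frac12,\ e(t',x')\le C\}$ has measure at least $c$. On this set the parameters $(\log\varrho,\mathbf u,\log\beta)$ are bounded. Given a generic point $(t,x)$, choose a generic $t'\in(0,2)$ with $|t'-t|\ge\frac12$. The slopes $v_1\in[-1,1]$ of the lines joining $(t,x)$ to this set have measure at least $c/2$. Moreover,
$$\int_{-1}^1\int_0^2\varrho(s,x+(s-t)v_1)\,ds\,dv_1\le C\int_0^2|s-t|^{-5/7}\|\varrho(s)\|_{L^{7/5}}\,ds\le C.$$

By Fubini, Chebyshev and (7.2), for a.e. $(t,x)$ we have $|\log\bar F(t,x,v)|\le C$ on a subset of $[-1,1]^3$ whose measure is bounded below. A quadratic polynomial bounded on such a set has bounded coefficients, by the Remez inequality. Hence
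$$\log\bar F=A+B\cdot v-\beta|v|^2/2\qquad\text{with }A,B,\beta\in L^\infty_{t,x}.$$

*Step 3: the limit is homogeneous.* The function $\log\bar F$ solves the Vlasov equation in distributions. Comparing the coefficients of monomials in $v$ gives
$$\partial_x\beta=\partial_t\beta=0,\qquad\partial_xB=0,\qquad\partial_tB_2=\partial_tB_3=0,\qquad\partial_tB_1+\partial_xA=\beta\bar E.$$
Integrating the last equation in $x$ shows that $B_1$ is constant. So $\partial_x\log\varrho=\beta\bar E$, and
$$\beta\int\bar E^2\,dx=-\lambda\int(\varrho-1)\log\varrho\,dx\le0.$$
Therefore $\bar E=0$, $\varrho=1$ and $\bar F=M\in\mathcal M$.

*Step 4: strong convergence.* Write $f^r=f\mathbf 1_{|v|\le r}$. On bounded subsets of $L^2_v$, the map $f\mapsto Q^+(f^r,f^r)$ is weakly continuous. By (F3), it is continuous from the weak topology to the strong one. So (7.1) and the $L^2$ bound imply that $Q^+(F_n^r,F_n^r)\to Q^+(M^r,M^r)$ in measure. Also $L[F_n]\to L[M]>0$ locally in measure, and
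$$F_nL[F_n]\ge Q^+(F_n^r,F_n^r)-|Q(F_n,F_n)|.$$
Let $n\to\infty$ and then $r\to\infty$. Since $Q^+(M,M)=ML[M]$, we find that $(M-F_n)_+\to0$ locally in measure, and hence in $L^1$. The masses are equal, so $F_n\to M$ in $L^1_{t,x,v}$.

Finally, $\|E_n\|_{L^\infty}\le\lambda\|F_n-M\|_{L^1}$ and
$$\Big|\frac d{dt}\|F_n-M\|_{L^1}\Big|\le\nu_n\mathcal Q_n+C\|E_n\|_{L^\infty}.$$
The right side tends to zero in $L^1(0,2)$, so the convergence is uniform in time. ∎

**Proof of Theorem 2(b).** By Proposition 7.1, for each $\varepsilon$ there is $\delta>0$, independent of $\nu$, with the following property. If $|J|=2$ and $\int_J\mathcal D\le\delta$, then $\|E\|_{L^\infty}+\operatorname{dist}_{L^1}(F,\mathcal M)\le\varepsilon$ on $J$. By (3.2), at most $C/(\nu\delta)$ of the intervals $[2n,2n+2]$ have $\int\mathcal D>\delta$. ∎

Now fix $\nu$. Proposition 7.1 applies to every sequence $t_n\to\infty$. By (6.3), momentum and energy pass to the limit, so $M=\mu$. Hence $F(t)\to\mu$ in $L^1$ and in $L^2$. By (6.5),
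$$\|F(t)-\mu\|_k\to0\quad\text{for every }k.\tag{7.3}$$

## 8. The exponential rate

After a Galilean transformation and a rescaling of $t$ and $v$, we may assume $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. This leaves $\nu$ unchanged and divides $\lambda$ by the temperature. In this section $c$ depends only on $\lambda$ and $\nu_0$. Let $H=L^2(\mu^{-1}dx\,dv)$.

### The linearized equation

Consider
$$\partial_th=\mathbf Gh:=-v_1\partial_xh+E[h]v_1\mu+\nu\mathbf Lh.$$
By (F4),
$$\frac d{dt}\Big(\|h\|_H^2+\lambda^{-1}\int E[h]^2\Big)\le-c\nu\|\langle v\rangle^{1/2}h^\perp\|_H^2.\tag{8.1}$$

Let $r,j,\theta,\Pi_i,q$ be the moments of $h$ against, respectively,
$$1,\qquad v,\qquad\tfrac13(|v|^2-3),\qquad v_1v_i-\tfrac13\delta_{1i}|v|^2,\qquad v_1(|v|^2-5).$$
Then $Ph=(r+j\cdot v+\frac\theta2(|v|^2-3))\mu$, while $\Pi$ and $q$ depend only on $h^\perp$. Write $O$ for any term bounded in $L^2_x$ by $C\|h^\perp\|_H$. Taking moments gives
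$$\dot r=-\partial_xj_1,\qquad\dot j_i=-\partial_x\Pi_i+\delta_{1i}\big(E[h]-\partial_x(r+\theta)\big),\qquad\dot\theta=-\tfrac13\partial_x(q+2j_1),$$
$$\dot\Pi_i=-\partial_x\big((1+\tfrac13\delta_{1i})j_i+O\big)+O,\qquad\dot q=-\partial_x(5\theta+O)+O.$$

Let $z^\circ=z-\int z\,dx$, and let $\partial^{-1}z$ be the mean-zero primitive of $z^\circ$. Define
$$\mathcal B(h)=-\int\big(q\,\partial^{-1}\theta+2\Pi\cdot\partial^{-1}j+j_1\partial^{-1}r\big)\,dx.$$
Since $E[h]=\lambda\partial^{-1}r$, integration by parts gives
$$\dot{\mathcal B}\le-\int\big(5|\theta^\circ|^2+|j^\circ|^2+|r^\circ|^2+r^\circ\theta^\circ\big)+C\|h^\perp\|_H\big(\|h^\perp\|_H+\|(Ph)^\circ\|_H\big).$$

For small $\varepsilon=\varepsilon(\lambda,\nu_0)$, the form
$$\mathcal E(h)=\|h\|_H^2+\lambda^{-1}\int E[h]^2+\varepsilon\nu\mathcal B(h)$$
is equivalent to $\|h\|_H^2$. Combining the last estimate with (8.1) gives
$$\dot{\mathcal E}\le-c\nu\|\langle v\rangle^{1/2}h\|_H^2+C\Big|\iint(1,v,|v|^2)\,h\Big|^2.\tag{8.2}$$

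### Proof of Theorem 1(b)

Let $f=F-\mu$. Write $o(1)$ for quantities tending to zero as $t\to\infty$, with $\nu$ fixed. By (7.3), $\|E\|_{L^\infty}=o(1)$ and $L[F]=(1+o(1))L[\mu]$. Recall that $L[\mu]\ge c\langle v\rangle$.

Let $\mathbf m(v)=m\mathbf 1_{|v|\le m}$, with $m$ chosen below. For $t_0$ large, define $f_2$ on $[t_0,\infty)$ by
$$Df_2+\nu L[F]f_2=2\nu Q^+(f_2,\mu)-\nu\mu L[f]+Ev_1\mu+\mathbf m(f-f_2),\qquad f_2(t_0)=0.$$
Since $|Ev_1|\le\nu L[F]$, the operator on the left generates a contractive evolution on $H$. By (F4), the right side is a bounded affine function of $f_2\in H$. So there is a solution $f_2\in C([t_0,\infty);H)$. Its energy identity follows by integrating along characteristics.

By (6.4), the remainder $f_1=f-f_2$ satisfies
$$Df_1+\nu L[F]f_1=2\nu Q^+(f_1,\mu)+\nu Q^+(f,f)-\mathbf mf_1.$$

*Estimate of $f_1$.* Take $k=130$, $g=\langle v\rangle^k|f_1|$ and $y=\iint g^2$. By (2.2), (2.3) and Cauchy–Schwarz,
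$$2\int g\langle v\rangle^kQ_{\mathcal A}(|f_1|,\mu)\le\frac18\int g^2L[\mu]+C\Big(\int g^2\Big)^{1/2}\Big(\int g^2L[\mu]\Big)^{1/2}.$$
The two terms come from the regions $\langle v\rangle\ge k\langle u\rangle$ and $\langle v\rangle<k\langle u\rangle$. By (2.5) with exponent $k+3$,
$$\langle v\rangle^kQ_{\mathcal A}(\mu,|f_1|)\le C\langle v\rangle^{-2}\|g\|_{L^2_v}.$$
By (2.7),
$$\|\langle v\rangle^kQ^+(f,f)\|_{L^2}\le C\|\langle v\rangle^{k+4}f\|_{L^4}^2\le C\|f\|_{2k+8}\|f\|_{L^2}=o(1)\|f\|_{L^2}.$$
Consequently, for large $t$,
$$\tfrac12\dot y\le\iint g^2\big(-\tfrac\nu2L[\mu]+C-\mathbf m\big)+o(1)\big(y+\mathcal E(f_2)\big).$$
Choose $m$ so that $C-\mathbf m\le\frac\nu4L[\mu]$. Then, for large $t$,
$$\dot y\le-c\nu y+o(1)\,\mathcal E(f_2).\tag{8.3}$$

*Estimate of $f_2$.* Its equation can be written
$$\partial_tf_2=\mathbf Gf_2-E\partial_{v_1}f_2-\nu L[f]f_2+S,\qquad S=E[f_1]v_1\mu-\nu\mu L[f_1]+\mathbf mf_1.$$
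We have $\|S\|_H^2\le C_\nu y$. After an integration by parts in $v_1$, the two middle terms contribute $o(1)\|\langle v\rangle^{1/2}f_2\|_H^2$ to the derivative of $\mathcal E(f_2)$.

The conservation laws give $\iint(1,v,|v|^2)f=(0,0,-\lambda^{-1}\int E^2)$. So the last term of (8.2), with $h=f_2$, is at most $Cy+o(1)\mathcal E(f_2)$. Thus, for large $t$,
$$\frac d{dt}\mathcal E(f_2)\le-c\nu\mathcal E(f_2)+C_\nu y.\tag{8.4}$$

*Conclusion.* Fix $\eta>0$ with $\eta C_\nu\le c\nu/2$. By (8.3) and (8.4), the quantity $y+\eta\mathcal E(f_2)$ decays at rate at least $c\nu/2$ for large $t$. After decreasing $c$, we obtain $\|f(t)\|_{L^2}\le C_\nu e^{-c\nu t}$.

For large $t$ we have $L[F]\ge\frac12L[\mu]$, so (6.5) holds with an absolute constant $c_*$. Hence $\|f(t)\|_k\le C_\nu e^{-c\nu t}$ for every $k$, with $c$ independent of $k$. Finally $\|E\|_{C^1}\le C\|f\|_4$. Undoing the normalization proves Theorem 1(b). ∎
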